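# Seshadri constants at very general points: the bound $(n!)^{-1/n}$, and the Ein–Lazarsfeld conjecture for threefolds of degree at least two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a nef and big line bundle on a complex projective variety of dimension $n$, and let $x$ be a very general point. We prove that $\varepsilon(L,x)\ge (n!)^{-1/n}\sim e/n$. The best earlier bounds were asymptotic to $1/n$. Among bounds in terms of the minimal normalized degree of a subvariety, ours is optimal up to a factor $2$. For $n=3$ we prove the conjectured bound $\varepsilon(L,x)\ge1$ whenever $L^3\ge2$, and $\varepsilon(L,x)\ge 2/3$ when $L^3=1$.

## 1. Introduction

Varieties and curves are integral. For a nef line bundle $L$ on a complex projective variety $X$ of dimension $n$, the Seshadri constant at $x\in X$ is
$$\varepsilon(L,x)=\inf_{C\ni x}\frac{L\cdot C}{\operatorname{mult}_xC}.$$
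The Ein–Lazarsfeld conjecture [La2, Conjecture 5.2.4] predicts that $\varepsilon(L,x)\ge1$ if $L$ is nef and big and $x$ is very general.

### Known results

The conjecture holds for surfaces [EL]. In higher dimension, the known criteria have the following form: if $L^r\cdot V\ge N_r\,\varepsilon^r$ for all $r\ge1$ and all $r$-dimensional subvarieties $V$ through a very general point, then $\varepsilon(L,x)\ge\varepsilon$.

* Küchle and Steffens [KS, Theorem 3.4] give a family of such criteria depending on parameters $\alpha_i$. The choice $\alpha_i=1$ gives $N_r=n^n$ and $\varepsilon(L,x)\ge n^{-n}$.
* Ein, Küchle and Lazarsfeld [EKL] obtain $N_r=r^r$ and $\varepsilon(L,x)\ge1/n$. Nakamaye [Na] improved the latter to $(3n+1)/(3n^2)$.
* Ballaÿ [Ba], using work of Ambro and Ito [AI], obtains $N_r=(r+1)^{r-1}$ and $\varepsilon(L,x)\ge (n+1)^{1/n-1}$.

For threefolds, Cascini and Nakamaye [CN] proved $\varepsilon(L,x)>1/2$. To my knowledge, [Ba] and [CN] are the best published bounds.

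### New results

**Theorem A.** *Let $L$ be a nef line bundle on a projective variety $X$ of dimension $n$, and let $x$ be very general. Then*
$$\varepsilon(L,x)\ \ge\ \min_{V\ni x,\ r=\dim V\ge 1}\Big(\frac{L^r\cdot V}{r!}\Big)^{1/r}.$$
*In particular, if $L$ is nef and big, then $\varepsilon(L,x)\ge (n!)^{-1/n}$.*

Thus one can take $N_r=r!$.

**Theorem B.** *Let $L$ be a nef and big line bundle on a projective threefold, and let $x$ be very general. If $L^3\ge2$, then $\varepsilon(L,x)\ge1$. If $L^3=1$, then $\varepsilon(L,x)\ge2/3$.*

| dimension | previous bound | this paper |
|---|---|---|
| $3$, with $L^3\ge2$ | $1/2$ | $1$ (optimal) |
| $3$, with $L^3=1$ | $1/2$ | $2/3$ |
| $4$ | $0.299\ldots$ | $0.451\ldots$ |
| $10$ | $0.115\ldots$ | $0.220\ldots$ |
| $n\to\infty$ | $(1+o(1))/n$ | $(e+o(1))/n$ |

The middle column lists the universal bounds. For $L^3\ge2$, the criterion of [Ba] gives the slightly better value $3^{-1/2}$.

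By [EKL, Lemma 1.4], for nef and big $L$ each of our bounds, decreased by any $\delta>0$, holds on a dense Zariski-open set. On a smooth minimal threefold of general type, $K_X^3$ is even by Riemann–Roch, so Theorem B gives $\varepsilon(K_X,x)\ge1$.

Theorem B rests on a three-dimensional analogue of the inequality $C^2\ge m(m-1)$ of [EL].

**Theorem C.** *In the situation of Theorem B, let $C$ be a curve with $m=\operatorname{mult}_xC\ge2$, and put $d=L\cdot C$. Then either $C$ lies on a surface $V$ with $m(m-1)\,(L^2\cdot V)\le d^2$, or*
$$L^3\le \frac{2(m+1)\,d^3}{m^2(m-1)^2}.$$

The constant $2$ is optimal. On a smooth quadric threefold, the tangent hyperplane section at $x$ contains curves with $d=m+2$ for every $m$. For large $m$ the first alternative fails, and the right-hand side tends to $2=L^3$.

We do not prove the conjecture for threefolds with $L^3=1$, or in dimension at least $4$. Also, for small $\alpha_i$ the criterion of [KS] asks less of $L^n$ than Theorem A does, and much more of low-dimensional subvarieties. In that range the two criteria are not comparable.

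### Method

Chains of curves (§2) and differentiation in parameter directions (§4) come from [EKL]. The study of the volume of $\pi^*L-tE$ on the blow-up of $x$, as $t$ varies, follows [Na, CN]. There are two new ingredients.

The first is a linear independence statement in characteristic $p$ (Proposition 3.1). Frobenius was applied to Seshadri constants in a different way in [MS]. The second is a differential equation for the volume (Proposition 5.1), which lets us use the full multiplicity of a curve however degenerate its singularity is.

## 2. Connecting families of curves

### Generic points

The letter $k$ always denotes a countable algebraically closed subfield of $\mathbb C$. For a complex point $x$ of a variety defined over $k$, let $\operatorname{Loc}(x/k)$ be the smallest closed subvariety defined over $k$ that contains $x$. Its dimension is $\operatorname{trdeg}_kk(x)$. The point is *$k$-generic* if $\operatorname{Loc}(x/k)$ is the whole variety. The group $\operatorname{Aut}(\mathbb C/k)$ acts transitively on the $k$-generic points.

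Fix such a field $k_0$ over which $(X,L)$ is defined. We prove the theorems for every $k_0$-generic point $x$. These points form the complement of a countable union of proper subvarieties.

If $L$ is nef and big, a multiple of $L$ is the sum of an ample and an effective divisor, both defined over $k_0$. The effective divisor misses $x$. Hence
$$L^{\dim V}\cdot V\ge1\quad\text{for every subvariety }V\ni x. \tag{2.1}$$

### Families

The next two definitions make sense over any algebraically closed field.

A *family of $m$-pointed curves* on a projective variety $X$ consists of:

* a smooth projective morphism of varieties $Z\to B$, whose fibres $Z_b$ are connected curves;
* an effective Cartier divisor $\Sigma\subset Z$, finite and flat of degree $m\ge1$ over $B$;
* a dominant morphism $\xi:B\to X$ and a morphism $\mathrm{ev}:Z\to X$.

Writing $s:Z\to B\to X$ for the composite with $\xi$, we require that $s|_\Sigma=\mathrm{ev}|_\Sigma$ as morphisms of schemes. In particular, $\mathrm{ev}$ is dominant.

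For a line bundle $M$ on $X$, put $\deg_ZM=\deg(\mathrm{ev}^*M|_{Z_b})$. The ideal of $\xi(b)$ pulls back into $\mathcal O_{Z_b}(-\Sigma_b)$. Therefore:

> $(*)$ If a section $\sigma$ of $M$ vanishes to order at least $j$ at $\xi(b)$, and $jm>\deg_ZM$, then $\mathrm{ev}^*\sigma$ vanishes identically on $Z_b$.

A sequence $Z_1,\dots,Z_N$ of such families *connects* $X$ if there are a variety $W$ and dominant morphisms $w_i:W\to Z_i$ such that

* $\mathrm{ev}_i\circ w_i=s_{i+1}\circ w_{i+1}$ for $i<N$, and
* $(s_1\circ w_1,\ \mathrm{ev}_N\circ w_N):W\to X\times X$ is dominant.

**Lemma 2.1.** *Let $x\in X$ be $k_0$-generic, and let $C$ be a curve with $\operatorname{mult}_xC=m\ge1$. There is a field $k\supset k_0$ with the following properties.*

1. *The variety $V=\operatorname{Loc}(x/k)$ contains $C$.*
2. *There is a family $Z$ of $m$-pointed curves on $V$, one of whose members is the normalization of $C$, such that $Z,\dots,Z$ connects $V$. All these data are defined over $k$.*

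*Proof.* Among the fields $k\supset k_0$ satisfying (1), of which $k_0$ is one, choose one with $r=\dim V$ minimal.

The scheme-theoretic preimage of $x$ in the normalization $\widetilde C$ is a divisor of degree $m$. Spread out $\widetilde C$, this divisor, the map $\widetilde C\to V$ and the point $x$ over a finitely generated $k$-subalgebra of $\mathbb C$. We obtain a family $Z\to B$ defined over $k$, and a $k$-generic point $b\in B$ with $Z_b=\widetilde C$ and $\xi(b)=x$. The map $\xi:B\to V$ is dominant because $x$ is $k$-generic in $V$.

Let $k'$ be the algebraic closure of $k(x)$. We construct $k$-generic points $x_0=x,x_1,x_2,\dots$ of $V$. Given $x_i$, choose $\tau_i\in\operatorname{Aut}(\mathbb C/k)$ with $\tau_i(x)=x_i$, and put
$$b_i=\tau_i(b),\qquad C_i=\mathrm{ev}(Z_{b_i})=\tau_i(C)\ni x_i.$$
Choose $z_i\in Z_{b_i}$ generic over the algebraic closure of $k'(b_i)$, and put $x_{i+1}=\mathrm{ev}(z_i)$.

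The point $z_i$ is $k$-generic in $Z$. Every closed set defined over $k'$ that contains $x_{i+1}$ contains $C_i$, and hence $x_i$. So $x_{i+1}$ is $k$-generic in $V$, and the varieties $F_i=\operatorname{Loc}(x_i/k')\subset V$ satisfy
$$F_i\cup C_i\subset F_{i+1}.$$

If $F_{i+1}=F_i$, then $C\subset\tau_i^{-1}(F_i)=\operatorname{Loc}(x/\tau_i^{-1}k')$. By minimality of $r$, this forces $F_i=V$. Hence the $F_i$ grow strictly until they equal $V$, and $F_r=V$. Thus $(x_0,x_r)$ is $k$-generic in $V\times V$. Take $W=\operatorname{Loc}((z_0,\dots,z_{r-1})/k)\subset Z^r$ with its projections. ∎

## 3. Frobenius and the proof of Theorem A

**Proposition 3.1.** *Let $X$ be a projective variety of dimension $n$ over an algebraically closed field $\Omega$ of characteristic $p>0$. Suppose that $X$ is connected by families $Z_i$ of $m_i$-pointed curves whose maps $\mathrm{ev}_i$ are separable. If $M$ is a line bundle with $\deg_{Z_i}M<p\,m_i$ for all $i$, then*
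$$h^0(X,M)\le p^n.$$

*Proof.* Let $K=\Omega(X)$. Trivialize $M$ on a dense open set, and view a basis $\sigma_1,\dots,\sigma_h$ of $H^0(X,M)$ as elements of $K$. Consider the $K$-vector space
$$R=\Big\{a\in K^h:\ \sum_j a_j^p\sigma_j=0\Big\}.$$
Since $[K:K^p]=p^n$, it suffices to show that $R=0$.

Let $Z$ be one of the families. Put $K'=\Omega(Z)$ and
$$R'=\Big\{c\in K'^{\,h}:\ \sum_j c_j^p\,\mathrm{ev}^*\sigma_j=0\Big\}.$$
Clearly $\mathrm{ev}^*R\subset R'$. Since $K'$ is separable over $\mathrm{ev}^*K$, MacLane's criterion says that $K'^{\,p}$ and $\mathrm{ev}^*K$ are linearly disjoint over $\mathrm{ev}^*K^p$. Hence $\dim_{K'}R'=\dim_KR$.

We claim that also $s^*R\subset R'$. Let $a\in R$, let $b\in B$ be general, and put $y=\xi(b)$. The global section
$$\sigma_b=\sum_j a_j(y)^p\sigma_j=\sum_j\big(a_j(y)-a_j\big)^p\sigma_j$$
vanishes to order at least $p$ at $y$. By $(*)$, $\mathrm{ev}^*\sigma_b$ vanishes on $Z_b$. So the rational function $\sum_j(s^*a_j)^p\,\mathrm{ev}^*\sigma_j$ vanishes on the general fibre of $Z\to B$, and is therefore zero. This proves the claim.

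Let $\Phi$ be the matrix in reduced row echelon form whose rows are a basis of $R$. Both $s^*\Phi$ and $\mathrm{ev}^*\Phi$ are in reduced row echelon form, and the rows of each are a basis of $R'$. By uniqueness of that form, $s^*\Phi=\mathrm{ev}^*\Phi$.

This holds for every $Z_i$. Pulling back to $W$, and using that $W$ dominates $X\times X$, we get $\mathrm{pr}_1^*\Phi=\mathrm{pr}_2^*\Phi$. Thus the entries of $\Phi$ lie in $\Omega$. Any row of $\Phi$ would give a nontrivial $\Omega$-linear relation among the $\sigma_j$. Hence $R=0$. ∎

**Theorem 3.2.** *Let $X$ be a complex projective variety of dimension $n$, connected by families $Z_i$ of $m_i$-pointed curves. If $L$ is nef and $\deg_{Z_i}L\le\lambda m_i$ for all $i$, then*
$$L^n\le n!\,\lambda^n.$$

Equality holds for $\mathcal O(1,\dots,1)$ on $(\mathbb P^1)^n$ with its $n$ rulings.

*Proof.* By a limit argument we may assume $\lambda>0$. Spread out $X$, $L$, the families, $W$ and all the morphisms over a finitely generated subring $A\subset\mathbb C$.

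After inverting one element of $A$, the following properties hold in every geometric fibre. The varieties remain integral and keep their dimensions. The dominant maps remain dominant. The degrees are unchanged. Each $\mathrm{ev}_i$ is smooth on a dense open set, as it is in characteristic $0$. So every geometric fibre is connected by families with separable maps $\mathrm{ev}_i$.

For every large prime $p$ there is a geometric fibre $(X_p,L_p)$ of characteristic $p$. Put $q=\lceil p/\lambda\rceil-1$, so that $q\lambda<p$. Semicontinuity and Proposition 3.1 give
$$h^0(X,qL)\le h^0(X_p,qL_p)\le p^n.$$
Since $L$ is nef, $h^0(X,qL)=q^nL^n/n!+O(q^{n-1})$. As $p\to\infty$ we have $p/q\to\lambda$, and the theorem follows. ∎

**Proof of Theorem A.** Let $C$ be a curve through $x$, of multiplicity $m$ there. Let $V$ be given by Lemma 2.1, and put $r=\dim V$. Theorem 3.2 on $V$ gives
$$L^r\cdot V\le r!\,\Big(\frac{L\cdot C}{m}\Big)^r. \tag{3.1}$$
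This is the first assertion. The second follows from (2.1), because $(r!)^{1/r}$ increases with $r$. ∎

**Corollary 3.3.** *If $L$ is ample on an abelian variety $A$, then*
$$\varepsilon(L,0)\ge\min_{A'}h^0(A',L|_{A'})^{1/\dim A'},$$
*where $A'$ runs over the nonzero abelian subvarieties of $A$.*

*Proof.* Let $C\ni0$ be a curve. For large $N$, the $N$-fold sum $C+\dots+C$ is an abelian subvariety $A'$, of dimension $r$ say. The family of translates $Z=A'\times\widetilde C$ connects $A'$, with $W=A'\times\widetilde C^N$. Apply Theorem 3.2 and $h^0(A',L|_{A'})=(L^r\cdot A')/r!$. ∎

**Remark 3.4 (optimality up to a factor 2).** Let $c_n$ be the largest constant such that
$$\varepsilon(L,x)\ge c_n\min_{V\ni x}(L^{\dim V}\cdot V)^{1/\dim V}$$
always holds at very general points in dimension $n\ge2$. Then
$$(n!)^{-1/n}\le c_n<2\,(n!)^{-1/n}.$$

The lower bound follows from Theorem A. For the upper bound, take the Jacobian $(J,\theta)$ of a very general hyperelliptic curve of genus $n$, with involution $\iota$. The map $y\mapsto y-\iota(y)$ has $\theta$-degree $4n$ and sends the $2n+2$ Weierstrass points to $0$. So $\varepsilon(\theta,x)\le 2n/(n+1)$ for all $x$, a bound due to Steffens (see [La1]).

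The monodromy of the hyperelliptic family has finite index in $\mathrm{Sp}_{2n}(\mathbb Z)$ [AC]. Hence the class of an $r$-dimensional subvariety $V$ is a multiple of $\theta^{n-r}$. As $\theta^{n-r}/(n-r)!$ is an indivisible integral class, we get $\theta^r\cdot V\ge n!/(n-r)!\ge(n!)^{r/n}$. This gives the upper bound.

## 4. Differentiation

The following is a form of the differentiation lemma of [EKL, §2]. We use the standard fact that, on a smooth projective variety defined over $k$, every line bundle is numerically equivalent to one defined over $k$.

**Lemma 4.1.** *Let $X$ be smooth, projective and defined over $k$, and let $x$ be $k$-generic. Let $M$ be a line bundle defined over $k$, and let $0\ne\sigma\in H^0(X,M)$ be any complex section.*

1. *For every subvariety $T\ni x$ there is $\sigma'\in H^0(X,M)$ with $\sigma'|_T\ne0$ and $\operatorname{ord}_x\sigma'\ge\operatorname{ord}_x\sigma-\operatorname{ord}_T\sigma$.*
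2. *If $C$ is a curve with $\operatorname{mult}_xC=m\ge1$, then $\operatorname{ord}_C\sigma\ge\operatorname{ord}_x\sigma-(M\cdot C)/m$.*

*Proof.* (1) Put $j=\operatorname{ord}_T\sigma$. Since $T$ lies in none of the countably many proper closed subsets defined over $k$, there is a point $y\in T$ that is $k$-generic in $X$ and has $\operatorname{ord}_y\sigma=j$.

Choose a nonempty affine open set with a trivialization of $M$ and étale coordinates $z_1,\dots,z_n$, all defined over $k$. It contains $x$ and $y$. The numbers $y_i=z_i(y)$ are algebraically independent over $k$. So there are $k$-derivations $\delta_i$ of $\mathbb C$ with $\delta_i(y_i)=1$ and $\delta_i(y_l)=0$ for $l\neq i$.

The operator $1\otimes\delta_i$ acts on $H^0(X,M)=H^0(X_k,M)\otimes_k\mathbb C$, and acts compatibly as a derivation of the coordinate ring of the open set. By the Leibniz rule, it lowers the order of vanishing at any closed point by at most $1$.

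Write $\sigma\equiv P(z-y)\pmod{\mathfrak m_y^{j+1}}$, with $P\ne0$ homogeneous of degree $j$. Then
$$(1\otimes\delta_i)\sigma\equiv-(\partial_iP)(z-y)\pmod{\mathfrak m_y^{j}}.$$
After $j$ suitably chosen operators we obtain a section $\sigma'$ with $\sigma'(y)\ne0$ and $\operatorname{ord}_x\sigma'\ge\operatorname{ord}_x\sigma-j$.

(2) Apply (1) with $T=C$, and use $M\cdot C\ge m\operatorname{ord}_x\sigma'$. ∎

Let $D$ be a $\mathbb Q$-divisor defined over $k$, and let $t>0$ be rational. Call $(D,t)$ *mobile at $x$* if, for some $q\geq 1$, there are two members of $|qD|$ that have multiplicity at least $qt$ at $x$ and no common component through $x$.

**Lemma 4.2.** *Let $X$ and $x$ be as in Lemma 4.1. There is an ample divisor $H$ with the following property. For every prime divisor $S$ with $\nu=\operatorname{mult}_xS\ge2$ and every $q\ge1$, there is a $\mathbb Q$-divisor $D_q\equiv S+H/q$, defined over $k$, such that $(D_q,\nu-1)$ is mobile at $x$.*

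*Proof.* Take $H=K_X+(n+2)A$ with $A$ very ample. Then $H$ is ample. By Kodaira vanishing and Castelnuovo–Mumford regularity, every line bundle numerically equivalent to $H$ is globally generated.

Choose $M\equiv qS+H$ defined over $k$. It has a section whose divisor equals $qS$ near $x$. By Lemma 4.1(1), it has another section that does not vanish identically on $S$ and has order at least $q(\nu-1)$ at $x$. Put $D_q=M/q$. ∎

If $X$ is a surface and $S=C$ has multiplicity $m\ge2$ at $x$, this gives $D_q\cdot C\ge m(m-1)$. Letting $q\to\infty$ recovers the inequality of [EL]:
$$C^2\ge m(m-1). \tag{4.1}$$

## 5. Threefolds

### 5.1. Facts on volumes

We use the following results on a smooth projective threefold $Y$.

**(V1)** The volume is continuous on $N^1(Y)_{\mathbb R}$, and $\operatorname{vol}^{1/3}$ is concave on the big cone [La2, §2.2, §11.4]. On the big cone the volume is $C^1$ [BFJ, Theorem A]. Its derivative at $\alpha$ in the direction $\beta$ is written $3\langle\alpha^2\rangle\cdot\beta$. Homogeneity gives $\langle\alpha^2\rangle\cdot\alpha=\operatorname{vol}\alpha$. Monotonicity gives $\langle\alpha^2\rangle\cdot\beta\ge0$ for effective $\beta$.

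**(V2)** Let $\alpha$ be a big $\mathbb Q$-divisor and $\beta$ a nef class. Let $P_q$ be the free part of $|q\alpha|$ on a resolution of its base locus. As $q$ runs through the factorials,
$$q^{-3}P_q^3\to\operatorname{vol}\alpha,\qquad q^{-2}P_q^2\cdot\beta\to\langle\alpha^2\rangle\cdot\beta .$$
This is Fujita approximation; see [La2, §11.4] and [BFJ, §§2–3].

**(V3)** A big class $\alpha$ can be written as $P+N$, where $N$ is an effective $\mathbb R$-divisor, $\operatorname{vol}P=\operatorname{vol}\alpha$, and $P$ lies in the closed movable cone [Nk, Chapter III]. In particular, if $\eta$ is ample and $P+\eta$ is rational, then every $\mathbb Q$-divisor of class $P+\eta$ has a multiple whose linear system has no fixed component.

In §§5.2–5.4, $X$ is a smooth projective threefold defined over $k$, the point $x$ is $k$-generic, and $C$ is a curve with $m=\operatorname{mult}_xC\ge2$. Let $\pi:Y\to X$ be the blow-up of $x$, with exceptional divisor $E$. For a big class $\alpha$ on $Y$, put
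$$g(\alpha)=\langle\alpha^2\rangle\cdot E\ \ge 0.$$
This is a continuous function of $\alpha$. We write $a_+=\max(a,0)$.

### 5.2. Mobile classes

**Proposition 5.1.** *Suppose that $(D,t)$ is mobile at $x$ and that $\pi^*D-tE$ is big. Put $\lambda=(D\cdot C)/m$. Then*
$$g(\pi^*D-tE)\le t^2-m\,(t-\lambda)_+^2, \tag{5.1}$$
$$\operatorname{vol}(D)\ge(m-\sqrt m)\,t\,(t-\lambda)_+^2. \tag{5.2}$$

*Proof.* Put $\alpha_u=\pi^*D-uE$, $v(u)=\operatorname{vol}(\alpha_u)$ and $g(u)=g(\alpha_u)$. The class $\alpha_u$ is big for $u$ in a neighbourhood of $[0,t]$, and there $v'=-3g$.

In Steps 1 and 2 we assume that $D$ is nef. Then $\lambda>0$, since $D$ is big and $C$ passes through $x$.

*Step 1.* Define $\ell(u)=D^3-\langle\alpha_u^2\rangle\cdot\pi^*D$. We claim that
$$\ell(u)\ge m\lambda\,(u-\lambda)_+^2\qquad(0\le u\le t). \tag{5.3}$$

By continuity we may take $u$ rational. For divisible $q$, consider the linear system of members of $|qD|$ with multiplicity at least $qu$ at $x$. Write two general members as $G_1+F$ and $G_2+F$, where $F$ is the fixed divisor. By mobility, $x\notin\operatorname{Supp}F$, so $C\not\subset\operatorname{Supp}F$. Lemma 4.1(2) therefore gives
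$$\operatorname{mult}_CG_i\ge a:=q(u-\lambda)_+ .$$

Write the effective cycle $G_1\cdot G_2$ as $R+\Gamma$, where $\Gamma$ collects the components lying in the base locus of the moving part. If $a>0$, then $C$ occurs in $\Gamma$ with coefficient at least $a^2$. The cycle $R$ is the push-forward of the intersection of two general members of the free part $P_q$ of $|q\alpha_u|$. Since $D$ is nef,
$$P_q^2\cdot D=D\cdot R\le D\cdot G_1\cdot G_2-a^2\,(D\cdot C).$$

The divisors $G_1$ and $F$ have no common component, so
$$D\cdot G_1\cdot G_2\le D\cdot G_1\cdot(G_2+F)=q\,D^2\cdot G_1\le q^2D^3.$$
Divide by $q^2$ and apply (V2). This proves (5.3).

*Step 2.* Put $w(u)=D^3-v(u)$, so that $w'=3g$. The identity $v(u)=\langle\alpha_u^2\rangle\cdot\alpha_u$ reads
$$w(u)=\ell(u)+u\,g(u).$$
It follows that
$$\Big(\frac{w(u)}{u^3}\Big)'=-\frac{3\,\ell(u)}{u^4}.$$
Counting the conditions imposed by vanishing at $x$ gives $w(u)\le u^3$.

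If $t\le\lambda$, then $t\,g(t)\le w(t)\le t^3$, which is (5.1). If $t>\lambda$, integrate from $\lambda$ to $t$ and use (5.3):
$$\frac{w(t)}{t^3}\le1-\int_\lambda^t\frac{3m\lambda(u-\lambda)^2}{u^4}\,du=1-m\Big(1-\frac\lambda t\Big)^3 .$$
Therefore
$$t\,g(t)=w(t)-\ell(t)\le t^3-m(t-\lambda)^3-m\lambda(t-\lambda)^2=t\big(t^2-m(t-\lambda)^2\big).$$
This proves (5.1).

Since $g(t)\ge0$, (5.1) gives $m\lambda\ge(m-\sqrt m)\,t$. Now (5.2) follows from $D^3\ge\ell(t)$ and (5.3).

*Step 3: general $D$.* Let $q$ run through large factorials. Let $X_q\to X$ be a resolution of the base locus of $|qD|$, defined over $k$, and let $qA_q$ be the free part. Since $x$ is $k$-generic, $X_q\to X$ is an isomorphism near $x$, and the fixed part misses $x$. So the strict transform $C_q$ of $C$ has multiplicity $m$ at $x$, and
$$\lambda_q:=(A_q\cdot C_q)/m\le\lambda.$$
The sections of $qA_q$ are those of $qD$, with the same orders at $x$. Hence $(A_q,t)$ is mobile at $x$ for large $q$.

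Let $v_q(u)$ be the volume of $\pi^*A_q-uE$ on the blow-up of $X_q$ at $x$. For rational $u$ near $t$ and large $q$ we have
$$q^{-3}P_q^3\le v_q(u)\le v(u),$$
where $P_q$ is the free part of $|q\alpha_u|$. By (V2) and monotonicity in $u$, we get $v_q\to v$ pointwise near $t$.

For large $q$, the functions $v_q^{1/3}$ and $v^{1/3}$ are positive, concave and differentiable near $t$. Hence $v_q'(t)\to v'(t)$.

Apply the nef case to $A_q$. Since $\lambda_q\le\lambda$, both inequalities remain true with $\lambda$ in place of $\lambda_q$. Letting $q\to\infty$ gives (5.1), and $\operatorname{vol}(D)\ge A_q^3$ gives (5.2). ∎

### 5.3. Surfaces through $x$

In §§5.3–5.4 we assume in addition:

**(Conn)** The conclusion of Lemma 2.1 holds for $C$ and $k$ with $V=X$.

**Lemma 5.2.** *Every prime divisor $S\subset X$ satisfies*
$$2\,S\cdot C\ge(m-1)\operatorname{mult}_xS.$$

*Proof.* Put $\nu=\operatorname{mult}_xS$. If $\nu=0$, then $C\not\subset S$ and the claim is clear. Assume $\nu\ge1$.

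*Claim 1: $S\cdot C\ge m$.* Suppose not. By $(*)$ with $j=1$, for $z\in Z$ the condition $s(z)\in S$ implies $\mathrm{ev}(z)\in S$. So every chain parametrized by $W$ that starts at $x$ ends in $S$. But the image of $W$ contains a dense open subset of $X\times X$ defined over $k$, and $x$ is $k$-generic. Hence the endpoints of these chains are dense in $X$, a contradiction.

This settles the case $\nu\le2$. Assume $\nu\ge3$, and put $t=\nu-1$.

*Claim 2: $S\cdot C>(m-\sqrt m)\,t$.* Let $D_q\equiv S+H/q$ be as in Lemma 4.2. The class $\pi^*D_q$ is big and $\pi^*D_q-\nu E$ is pseudoeffective, so $\pi^*D_q-tE$ is big. From (5.1) and $g\ge0$ we get $D_q\cdot C\ge(m-\sqrt m)t$. In the limit, $S\cdot C\ge(m-\sqrt m)t$.

Suppose that equality holds, so that $t-(S\cdot C)/m=t/\sqrt m>0$. Passing to the limit in (5.2) shows that $S$ is big. Hence $\pi^*S-uE$ is big for $0\le u<\nu$. Passing to the limit in (5.1) now gives $g(\pi^*S-tE)=0$.

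The function $u\mapsto\operatorname{vol}(\pi^*S-uE)^{1/3}$ is concave and nonincreasing, and its derivative vanishes at $t$. It is therefore constant on $[0,t]$.

On the other hand, $S\equiv A+F$ with $A$ an ample and $F$ an effective $\mathbb Q$-divisor, both defined over $k$. In particular $x\notin\operatorname{Supp}F$. For small rational $u>0$ and divisible $q$, the system $|q(A+F)|$ therefore separates $qu$-jets at $x$. This gives $\operatorname{vol}(\pi^*S-uE)=\operatorname{vol}(S)-u^3$, a contradiction. Claim 2 follows.

Finally,
$$2(m-\sqrt m)(\nu-1)=(m-1)\nu-1+(\sqrt m-2)^2+(\nu-3)(\sqrt m-1)^2 .$$
So Claim 2 gives $2\,S\cdot C>(m-1)\nu-1$. Both sides are integers, and the lemma follows. ∎

### 5.4. The volume bound

**Proposition 5.3.** *Assume (Conn). Let $L$ be nef and big, and put $\lambda=(L\cdot C)/m$. Then*
$$L^3\le\frac{2m(m+1)}{(m-1)^2}\,\lambda^3.$$

*Proof.* Put $c=\frac{m+1}{m-1}$. Define a nonnegative function on $[0,\infty)$ by
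$$G(t)=\begin{cases}t^2-m(t-\lambda)_+^2,&0\le t\le c\lambda,\\[2pt] \big((c+1)\lambda-t\big)_+^2,&t\ge c\lambda.\end{cases}$$
We show that $g(\alpha)\le G(t)$ whenever $t>0$ and $\alpha=\pi^*L-tE$ is big. We may assume that $g(\alpha)>0$.

*Removing the fixed part.* Write $\alpha=P+N$ as in (V3). For all real $u$ we have $\operatorname{vol}(P-uE)\le\operatorname{vol}(\alpha-uE)$, with equality at $u=0$. Both sides are differentiable at $0$, so $g(P)=g(\alpha)$.

The divisor $E$ is not a component of $N$. Otherwise $\operatorname{vol}(\alpha-uE)$ would be constant for small $u\ge0$, and $g(\alpha)$ would vanish. So $N$ is the strict transform of an effective $\mathbb R$-divisor $F$ on $X$, and
$$P=\pi^*(L-F)-t'E,\qquad t'=t-\operatorname{mult}_xF\le t.$$

By (V3), $P$ is a limit of big $\mathbb Q$-divisors $\pi^*D_j-t_jE$, each having a multiple without fixed components. We may take $D_j$ defined over $k$ and $t_j\neq0$. Then $t_j>0$, because $E$ is not a fixed component. Hence $t'\ge0$, and each $(D_j,t_j)$ is mobile at $x$. Passing to the limit in (5.1) gives
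$$g(\alpha)\le t'^2-m\Big(t'-\lambda+\frac{F\cdot C}m\Big)_+^2 .$$

By Lemma 5.2, $F\cdot C\ge\frac{m-1}2(t-t')$. Put $y=(c+1)\lambda-t$. Substituting, we get $g(\alpha)\le h(t')$, where
$$h(u)=u^2-\frac{\big((m+1)u-(m-1)y\big)_+^2}{4m}.$$

*Maximizing $h$ on $[0,t]$.* If $y\le0$, then $h(u)\le0$ for all $u\ge0$, because $(m+1)^2\ge4m$. This contradicts $g(\alpha)>0$. So $y>0$.

For $0\le u\le y/c$ we have $h(u)=u^2$. For $u\ge y/c$ we have
$$h(u)=y^2-\frac{\big((m-1)u-(m+1)y\big)^2}{4m}.$$
Thus $h$ increases on $[0,cy]$, and its maximum on $[0,\infty)$ is $y^2$.

If $t\ge c\lambda$, this gives $g(\alpha)\le y^2=G(t)$. If $t\le c\lambda$, then $t\le cy$, so $g(\alpha)\le h(t')\le h(t)=G(t)$.

*Integrating.* The function $\operatorname{vol}(\pi^*L-tE)$ decreases from $L^3$ to $0$, and has derivative $-3g(\pi^*L-tE)$ while it is positive. Hence
$$L^3\le3\int_0^\infty G(t)\,dt=\big(c^3-m(c-1)^3+1\big)\lambda^3=\frac{2m(m+1)}{(m-1)^2}\,\lambda^3 .\qquad∎$$

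### 5.5. Proofs of Theorems C and B

Replace $X$ by a resolution defined over $k_0$, $L$ by its pull-back, and subvarieties through $x$ by their strict transforms. The resolution is an isomorphism near $x$, so degrees and multiplicities are unchanged.

**Proof of Theorem C.** Take $k$ and $V$ from Lemma 2.1. The point $x$ is $k$-generic in $V$, so it is a smooth point of $V$. Since $m\ge2$, we have $V\ne C$.

Suppose that $\dim V=2$. Apply (4.1) to the strict transform of $C$ on a resolution of $V$ defined over $k$. The Hodge index theorem gives $d^2\ge(L^2\cdot V)\,m(m-1)$.

Suppose that $V=X$. Then (Conn) holds, and Proposition 5.3 with $\lambda=d/m$ gives the second alternative. ∎

**Proof of Theorem B.** Let $C\ni x$ be a curve with $d=L\cdot C<m=\operatorname{mult}_xC$. By (2.1), $1\le d\le m-1$, so $m\ge2$.

In the preceding proof, the case $\dim V=2$ would give $d^2\ge m(m-1)>(m-1)^2$, which is impossible. So $V=X$, and
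$$L^3\le\frac{2(m+1)\,d^3}{m^2(m-1)^2}\le\frac{2(m^2-1)}{m^2}<2 .$$
Hence no such curve exists if $L^3\ge2$, and in that case $\varepsilon(L,x)\ge1$.

Now let $L^3=1$. If $m=2$, then $d=1$, and (3.1) with $V=X$ gives $1\le6/8$, which is false. So $m\ge3$, and
$$d^3\ge\frac{m^2(m-1)^2}{2(m+1)}.$$
For $m=3,4,5$ this forces $d\ge2,3,4$ respectively. For $m\ge6$ it gives
$$\Big(\frac dm\Big)^3\ge\frac{(m-1)^2}{2m(m+1)}\ge\frac{25}{84}>\frac8{27}.$$
In all cases $d/m\ge2/3$. ∎

## References

[AC] N. A'Campo, *Tresses, monodromie et le groupe symplectique*, Comment. Math. Helv. 54 (1979), 318–327.

[AI] F. Ambro, A. Ito, *Successive minima of line bundles*, Adv. Math. 365 (2020), 107045.

[Ba] F. Ballaÿ, *Lower bounds for Seshadri constants via successive minima of line bundles*, Proc. Amer. Math. Soc. (2023); arXiv:2203.07149.

[BFJ] S. Boucksom, C. Favre, M. Jonsson, *Differentiability of volumes of divisors and a problem of Teissier*, J. Algebraic Geom. 18 (2009), 279–308.

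[CN] P. Cascini, M. Nakamaye, *Seshadri constants on smooth threefolds*, Adv. Geom. 14 (2014), 59–79.

[EKL] L. Ein, O. Küchle, R. Lazarsfeld, *Local positivity of ample line bundles*, J. Differential Geom. 42 (1995), 193–219.

[EL] L. Ein, R. Lazarsfeld, *Seshadri constants on smooth surfaces*, Astérisque 218 (1993), 177–186.

[KS] O. Küchle, A. Steffens, *Bounds for Seshadri constants*, arXiv:alg-geom/9601018.

[La1] R. Lazarsfeld, *Lengths of periods and Seshadri constants of abelian varieties*, Math. Res. Lett. 3 (1996), 439–447.

[La2] R. Lazarsfeld, *Positivity in Algebraic Geometry I, II*, Springer, 2004.

[MS] M. Mustaţă, K. Schwede, *A Frobenius variant of Seshadri constants*, Math. Ann. 358 (2014), 861–878.

[Na] M. Nakamaye, *Seshadri constants at very general points*, Trans. Amer. Math. Soc. 357 (2005), 3285–3297.

[Nk] N. Nakayama, *Zariski-decomposition and Abundance*, MSJ Memoirs 14, 2004.
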